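\documentclass[12pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjec}[thm]{Conjecture}
\newtheorem{Th}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{expl}[thm]{Example}

\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ov}{\overline}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} #2\par\smallskip}

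\begin{document}

\title[Maximal tori in finite fusion systems]{Maximal tori and roots in finite fusion systems of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a finite $p$-group with an abelian normal subgroup whose exponent exceeds a certain absolute power of $p$. We show that every saturated fusion system over $S$ has a maximal torus, a Weyl group and roots, much as a $p$-local compact group does. Nothing is assumed about the rank of $S$ or about the fusion. The same method produces a nontrivial characteristic subgroup of $S$ that is normal in all finite groups of characteristic $p$ with Sylow subgroup $S$. As an application, if $S$ carries a fusion system of characteristic $p$-type with no nontrivial normal subgroup, then $S$ has maximal class.
\end{abstract}

\maketitle

\tableofcontents

A $p$-local compact group, in the sense of Broto, Levi and Oliver \cite{BLO}, comes with a maximal torus: the group of infinitely divisible elements of its Sylow subgroup. The fusion system cannot move the torus, and the Weyl group controls fusion inside it. This is the starting point of the classification program proposed by Gonz\'alez in \cite{Gon1}, where it is shown that the irreducible objects of rank $1$ come from $SO(2)$ and, when $p=2$, from $SO(3)$ and $SU(2)$.

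Every $p$-local compact group is a limit of finite ones \cite{Gon2}, and many known finite fusion systems, realizable or exotic, look like finite pieces of compact ones. One would like to use the Lie-theoretic picture in the classification of \emph{finite} fusion systems. The obstacle is that a finite $p$-group $S$ has no divisible elements. The most one can see in $S$ is an abelian normal subgroup of large exponent, and the fusion system has no evident reason to respect such a subgroup. Nor can one simply pass to a compact limit, unless the rank of $S$ is bounded.

In this paper we remove this obstacle for all primes, with constants that depend neither on $p$ nor on the rank. Our first result concerns finite groups. Recall that $G$ has \emph{characteristic $p$} if $C_G(O_p(G))\le O_p(G)$.

\begin{Th}\label{thmA}
Every finite $p$-group $S$ has a characteristic subgroup $X(S)$ with the following properties.
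\begin{enumerate}[(i)]
\item $X(S)$ contains $a^{p^{21}}$ for every element $a$ of every abelian normal subgroup of $S$.
\item $X(S)$ is normal in every finite group of characteristic $p$ that has $S$ as a Sylow $p$-subgroup.
\end{enumerate}
\end{Th}

Suppose for example that a group $G$, finite or not, is generated by finite subgroups of characteristic $p$ with a common Sylow $p$-subgroup $S$, and that no nontrivial subgroup of $S$ is normal in $G$. Then all abelian normal subgroups of $S$ have exponent at most $p^{21}$.

Theorem \ref{thmA} should be compared with the theorems of Glauberman \cite{Gl1}, Stellmacher \cite{St}, and Glauberman and Solomon \cite{GS}. They also give a single characteristic subgroup, but they require $G$ to be $p$-stable or $\Sigma_4$-free. Without such a hypothesis, the pushing-up theorem of Glauberman and Niles \cite{GN} gives a pair of characteristic subgroups, one of which is normal, for a restricted class of groups $G$.

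We turn to arbitrary saturated fusion systems. Write $\mho^j(P)$ for the subgroup of $P$ generated by the $p^j$-th powers. Let $\FF$ be a saturated fusion system over $S$, and let $T$ be an abelian normal subgroup of $S$. A \emph{root} of $(\FF,T)$ is a pair $(U,Q)$, where $U\le T$ is fully $\FF$-centralized and $U\le Q\le C_S(U)$, such that
\begin{enumerate}[(a)]
\item $Q/U\cong(\Z/p)^2$, and $\Aut_{C_\FF(U)}(Q)$ induces at least $SL_2(p)$ on $Q/U$; and
\item $C_{T/U}(Q)=(Q\cap T)/U$, and this group has order $p$.
\end{enumerate}
We call $U$ the \emph{kernel} of the root. The group $TQ/U$ has maximal class, and $T/U$ has index $p$ in it. The model to keep in mind is a dihedral subgroup of $SO(3)$ together with the action of $\Sigma_3$ on a four-subgroup.

\begin{Th}\label{thmB}
Let $S$ be a finite $p$-group and let $n\ge1$. Then $S$ has a characteristic abelian subgroup $T=T_n(S)$ of exponent at most $p^n$ such that the following hold for every saturated fusion system $\FF$ over $S$, with $W=\Aut_\FF(T)$.
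\begin{enumerate}[(i)]
\item If $S$ has an abelian normal subgroup of exponent at least $p^{2n+24}$, then $T$ has exponent $p^n$.
\item Let $X\le T$ and $\varphi\in\Hom_\FF(X,S)$. If $\varphi(X)$ is fully centralized, or is contained in $T$, then $\varphi$ is the restriction of an element of $W$.
\item A $W$-invariant subgroup of $\mho^{10}(T)$ is normal in $\FF$ if and only if it lies in the kernel of every root of $(\FF,T)$.
\end{enumerate}
\end{Th}

We regard $T$ as a maximal torus and $W$ as its Weyl group. Part (ii) is the finite counterpart of the control of fusion in \cite[Lemma 2.4]{BLO}. Part (iii) corresponds to the description of the center of a connected compact Lie group as the intersection of the kernels of its roots.

Our main application is to systems of \emph{characteristic $p$-type}, those in which the normalizers of all nontrivial fully normalized subgroups are constrained. If this is only required for the nontrivial normal subgroups of $S$, one speaks of \emph{parabolic characteristic $p$}. The classification of these systems is a major open problem (see \cite{He2,HS}). We show that large exponent occurs among them only in the smallest possible way.

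\begin{Th}\label{thmC}
Let $\FF$ be a saturated fusion system over a finite $p$-group $S$, with $O_p(\FF)=1$.
\begin{enumerate}[(i)]
\item If $\FF$ is of characteristic $p$-type, then either every abelian normal subgroup of $S$ has exponent at most $p^{51}$, or $S$ has maximal class and $\FF$ has an essential subgroup of order $p^2$.
\item If $\FF$ is of parabolic characteristic $p$, then $Z(S)$ has exponent at most $p^{20}$.
\end{enumerate}
\end{Th}

In the second case of (i), $S$ is dihedral or semidihedral if $p=2$. For odd $p$ one lands among the systems described by Grazian and Parker \cite{GP}, which include many exotic ones. The closest earlier bound we know of is Goldschmidt's, extended to fusion systems by Lynd and Park \cite{LP}. It only needs $O_p(\FF)=1$, but it bounds the exponent of $Z(S)$ in terms of the nilpotency class of $S$. For $p=2$, dihedral and semidihedral groups also appear as the unbounded exceptions in the generation theorems of Aschbacher \cite{A2} and Henke \cite{He1}.

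At the prime $2$ we can identify the rank one subsystem attached to a root in any fusion system. This is a finite version of the appearance of $SO(3)$ and $SU(2)$ in \cite{Gon1}, with no restriction on the rank.

\begin{Th}\label{thmD}
Let $\FF$ be a saturated fusion system over a finite $2$-group $S$, with $O_2(\FF)=1$. Suppose that $S$ has an abelian normal subgroup of exponent at least $2^{2n+24}$, where $n\ge15$. Then there is a fully centralized subgroup $U\le T_n(S)$, with $T_n(S)/U$ cyclic, such that $C_\FF(U)/U$ has a normal subsystem which is the $2$-fusion system of $PSL_2(q)$, for some odd $q$, over a dihedral group of order at least $2^{n-1}$.
\end{Th}

The proofs do not use the classification of finite simple groups. They rest on the observation that a quadratic automorphism of small order cannot act nontrivially on the elements of an abelian group that have roots of high order. This takes the place of $p$-stability. We combine it with the alternating construction that Glauberman used to define $K^\infty$ (\cite{Gl2}; see also \cite{Fl}), applied to abelian subgroups of bounded exponent. The study of a product of two conjugate abelian normal subgroups in Section \ref{secB} is a familiar device from pushing up.

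Section \ref{background} collects the background. Section \ref{secA} contains the generation theorem on which everything else depends, and the proof of Theorem \ref{thmA}. Theorems \ref{thmB}, \ref{thmC} and \ref{thmD} are proved in the next three sections. The last section gives examples and explains what remains open.

\section{Background on fusion systems and related notions}\label{background}

From now on all groups are finite. We write $c_x$ for conjugation by $x$. For an abelian $p$-group $A$, we write $\Omega_j(A)$ for the subgroup of elements of order dividing $p^j$. We often use the following fact without comment: if $P$ and $M$ are subgroups of a $p$-group, $P$ normalizes $M$, and $M\not\le P$, then $N_M(P)\not\le P$.

\begin{lmm}\label{classical}
Let $P$ be a $p$-group.
\begin{enumerate}[(i)]
\item Let $n\ge2$, and let $A$ be maximal among the abelian normal subgroups of $P$ of exponent dividing $p^n$. Then every element of $C_P(A)$ of order dividing $p^n$ lies in $A$.
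\item A $p'$-automorphism of $P$ that fixes all elements of order dividing $p^2$ is trivial.
\item $P$ has a characteristic subgroup of exponent dividing $p^2$ on which every nontrivial $p'$-automorphism of $P$ acts nontrivially.
\item If $P$ has a self-centralizing subgroup of order $p^2$, then $P$ has maximal class.
\end{enumerate}
\end{lmm}

\begin{proof}
Part (i) is a theorem of Alperin and (iv) is due to Suzuki. For (i), (ii) and (iv) see \cite[III.12.1, IV.5.12, III.14.23]{Hu}. For (iii), let $C$ be a critical subgroup of $P$ \cite[Theorem 5.3.11]{Gor}. Since $[C,C]$ is central in $C$ and has exponent dividing $p$, the map $x\mapsto x^{p^2}$ is a homomorphism on $C$. By (ii), its kernel has the required property.
\end{proof}

An automorphism $x$ of an abelian group $A$ is \emph{quadratic} if $(x-1)^2=0$ on $A$.

\begin{lmm}\label{linear}
Let $A$ be an abelian $p$-group and let $x\in\Aut(A)$.
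\begin{enumerate}[(i)]
\item If $x$ is quadratic, then $x^{p^n}=1$ if and only if $x$ centralizes $\mho^n(A)$.
\item If $x^{p^3}=1$ and $x$ is quadratic on $\Omega_3(A)$, then $x$ centralizes $\mho^4(A)$.
\item If $x^p=1$ and $x$ centralizes $\Omega_2(A)$, then $x$ centralizes $\mho^1(A)$.
\item If $Y\cong(\Z/p)^2$ acts on $A$, then $\mho^1(A)\le\gen{C_A(y)\mid 1\ne y\in Y}$.
\end{enumerate}
\end{lmm}

\begin{proof}
We write $A$ additively. In (i) we have $x^{p^n}-1=p^n(x-1)$.

For (ii), let $f_i$ be the $p^i$-th cyclotomic polynomial, and let $A_i$ be the kernel of $f_i(x)$, for $i=1,2,3$. Then $A_i$ is a module over $\Z[\zeta]$, where $\zeta$ is a primitive $p^i$-th root of unity acting as $x$. In this ring $(\zeta-1)^2$ divides $p^2$, and it divides $p$ if $i\ge2$. Hence $\Omega_3(A_1)$ is killed by $p^2$, while $\Omega_3(A_2)$ and $\Omega_3(A_3)$ are killed by $p$. It follows that $p^2A_1=pA_2=pA_3=0$. Starting from $(x-1)f_1(x)f_2(x)f_3(x)=0$, we obtain in turn
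$$p(x-1)f_1(x)f_2(x)=0,\qquad p^2(x-1)f_1(x)=0,\qquad p^4(x-1)=0.$$

In (iii), $(x-1)A\le A_1$, and $f_1(x)$ acts on $\Omega_2(A_1)$ as multiplication by $p$. So $pA_1=0$.

For (iv), the sum of the norm elements of the $p+1$ subgroups of order $p$ in $Y$ equals $p$ plus the norm element of $Y$.
\end{proof}

Our reference for fusion systems is \cite{AKO}. Let $\FF$ be a saturated fusion system over $S$. Besides the Sylow and extension axioms, we need the following facts.

\begin{enumerate}[(F1)]
\item Normalizers of fully normalized subgroups, centralizers of fully centralized subgroups, and quotients by central subgroups are saturated \cite[\S I.5, \S II.5]{AKO}.

\item Every morphism defined on $X\le S$ is a composite of restrictions of automorphisms of $S$ and of essential subgroups of order at least $|X|$. An essential subgroup $P$ is centric and fully normalized, and $O_p(\Aut_\FF(P))=\Inn(P)$. If $H_P\le\Aut_\FF(P)$ is generated by the automorphisms that extend in $\FF$ to strictly larger subgroups, then $H_P/\Inn(P)$ is strongly $p$-embedded in $\Out_\FF(P)$ \cite[\S I.3]{AKO}. Consequently, if $H_P\le H<\Aut_\FF(P)$ and $g\notin H$, then every $p$-element of $H\cap gHg^{-1}$ is inner.

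\item A subgroup is normal in $\FF$ if and only if it is contained in, and invariant under $\Aut_\FF(P)$ for, each $P$ which is essential or equal to $S$. An abelian subgroup is normal if and only if it is strongly closed \cite[\S I.4]{AKO}. If $M$ is normal in $\FF$ and $Q\le S$, then $\Aut_M(Q)$ is a normal $p$-subgroup of $\Aut_\FF(Q)$.

\item $\FF$ is constrained if and only if $\FF=\FF_S(G)$ for a group $G$ of characteristic $p$ with Sylow $p$-subgroup $S$ \cite[Theorem III.5.10]{AKO}.

\item If $X$ is fully centralized, then $C_\FF(X)$ is constrained if and only if the normalizer of a fully normalized conjugate of $X$ is constrained \cite{He2}.
\end{enumerate}

Normal subsystems are understood in the sense of Aschbacher \cite{A1}. Let $\DD\subseteq\FF$ be a saturated subsystem over $\Delta$ with $\Aut_\DD(\Delta)=\Inn(\Delta)$. Then $\DD$ is normal if $\Delta$ is strongly closed and, for all $X\le Y\le\Delta$ and $\gamma\in\Hom_\FF(Y,S)$, conjugation by $\gamma$ carries $\Hom_\DD(X,Y)$ onto $\Hom_\DD(\gamma(X),\gamma(Y))$.

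\section{A generation theorem and the proof of Theorem \ref{thmA}}\label{secA}

In this section we construct a characteristic subgroup $K(S)$. We then show that the part of a fusion system which does not normalize $K(S)$ acts trivially on high powers of elements of abelian normal subgroups.

\begin{defi}
Let $P$ be a $p$-group and $n\ge2$. Let $E_n(P)$ be the product of all abelian normal subgroups of $P$ of exponent dividing $p^n$, and set
$$D_n(P)=C_P(E_n(P)),\qquad I_n(P)=\{x\in D_n(P)\mid x^{p^n}=1\}.$$
We abbreviate $D(P)=D_6(P)$ and $I(P)=I_6(P)$.
\end{defi}

By Lemma \ref{classical}(i), $I_n(P)\subseteq E_n(P)$. Hence $I_n(P)$ is a central subgroup of $D_n(P)$, and it is characteristic in $P$.

\begin{lmm}\label{powers}
Let $P$ be a $p$-group and let $M\unlhd P$. Suppose that all elements of $M$ of order dividing $p^n$ are central in $M$, where $n\ge 2$. Then $x^{p^n}\in D_n(P)$ for all $x\in M$.
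\end{lmm}

\begin{proof}
Let $A\unlhd P$ be abelian of exponent dividing $p^n$. Then $[A,x]\le A\cap M\le Z(M)$, so $x$ is quadratic on $A$. By Lemma \ref{linear}(i), $x^{p^n}$ centralizes $A$.
\end{proof}

\begin{lmm}\label{coprime}
Let $\theta$ be a $p'$-automorphism of a $p$-group $P$ which centralizes $\mho^4(I(P))$. Let $M\unlhd P$ be a subgroup whose elements of order dividing $p^6$ are central in $M$. Then $\theta$ centralizes $\mho^{10}(M)$.
\end{lmm}

\begin{proof}
Set $D=D(P)$ and $I=I(P)$. An element of $D/\Omega_4(I)$ of order dividing $p^2$ is the image of some $x\in I$. Since $\theta$ fixes $x^{p^4}$, we have $\theta(x)x^{-1}\in\Omega_4(I)$. By Lemma \ref{classical}(ii), $\theta$ acts trivially on $D/\Omega_4(I)$. As $\Omega_4(I)$ is central in $D$, it follows that $\theta$ fixes $d^{p^4}$ for every $d\in D$. Now apply Lemma \ref{powers}.
\end{proof}

\begin{defi}
For $H\le P$, let $\Lambda_P(H)$ be the subgroup generated by the abelian subgroups of $P$ that have exponent dividing $p^3$ and are normalized by $H$. The operator $\Lambda_P$ reverses inclusions, so the sequence
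$$P\ge\Lambda_P^2(P)\ge\Lambda_P^4(P)\ge\cdots$$
is decreasing. Let $K(P)$ be its eventual value, and set
$$L(P)=\Lambda_P^2(P),\qquad C(P)=C_P(K(P)).$$
\end{defi}

These subgroups are characteristic in $P$. Every value of $\Lambda_P$ contains $\Lambda_P(P)=E_3(P)$. In particular $E_3(P)\le K(P)\le L(P)$.

\begin{lmm}\label{KL}
Let $S$ be a $p$-group.
\begin{enumerate}[(i)]
\item $L(S)$ centralizes $\mho^4(A)$ for every abelian normal subgroup $A$ of $S$.
\item If $L(S)\le P\le S$, then $K(P)=K(S)$.
\end{enumerate}
\end{lmm}

\begin{proof}
The group $L(S)$ is generated by abelian subgroups $Y$ of exponent dividing $p^3$ that are normalized by $E_3(S)$, and hence by $\Omega_3(A)$. For such $Y$ we have $[\Omega_3(A),Y,Y]=1$. So (i) follows from Lemma \ref{linear}(ii).

For (ii), suppose that $E_3(S)\le H\le P$. Then $\Lambda_S(H)\le\Lambda_S(E_3(S))=L(S)\le P$. Thus $\Lambda_P(H)=\Lambda_S(H)$, and this subgroup again lies between $E_3(S)$ and $P$. By induction, $\Lambda_P^m(P)=\Lambda_S^m(P)$ for all $m$. Applying $\Lambda_S^{2m}$ to $\Lambda_S^2(S)\le P\le S$ gives
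$$\Lambda_S^{2m+2}(S)\le\Lambda_P^{2m}(P)\le\Lambda_S^{2m}(S),$$
and (ii) follows by taking $m$ large.
\end{proof}

\begin{lmm}\label{dichotomy}
Let $P\le S$. If no element of $N_S(P)\setminus P$ centralizes $\mho^4(I(P))$, then $L(S)\le P$.
\end{lmm}

\begin{proof}
We first show that $E_6(S)\le P$. Otherwise there is an abelian normal subgroup $A$ of $S$, of exponent dividing $p^6$, with $A\not\le P$. Choose $a\in N_A(P)\setminus P$ with $a^p\in P$. Then $[I(P),a]\le A$, so $a$ is quadratic on $I(P)$. Also $a^p\in A\cap P\le E_6(P)$ centralizes $I(P)$. By Lemma \ref{linear}(i), $a$ centralizes $\mho^1(I(P))$, against the hypothesis.

Thus $E_6(S)\le E_6(P)$, and so $I(P)\le I(S)$. Since $I(S)$ is an abelian normal subgroup of $S$, Lemma \ref{KL}(i) shows that $L(S)$ centralizes $\mho^4(I(P))$. Hence $N_{L(S)}(P)\le P$, and so $L(S)\le P$.
\end{proof}

\begin{defi}
Let $\FF$ be a saturated fusion system over $S$. An automorphism $\alpha\in\Aut_\FF(P)$ is \emph{basic of the first kind} if $K(S)\le P$ and $\alpha(K(S))=K(S)$. It is \emph{basic of the second kind} if $P$ is essential and $\alpha$ is a $p'$-element that centralizes $\mho^4(I(P))$.
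\end{defi}

\begin{prop}\label{generation}
Let $\FF$ be a saturated fusion system over $S$, and let $P$ be essential. Then either all elements of $\Aut_\FF(P)$ are basic of the first kind, or $\Aut_\FF(P)$ is generated by $H_P$ and basic automorphisms of the second kind. Every morphism in $\FF$ is a composite of restrictions of basic automorphisms.
\end{prop}

\begin{proof}
If $L(S)\le P$, then $K(S)=K(P)$ is characteristic in $P$, and the first alternative holds. Otherwise $R=C_{N_S(P)}(\mho^4(I(P)))$ is not contained in $P$, by Lemma \ref{dichotomy}. Let $J$ be the centralizer of $\mho^4(I(P))$ in $\Aut_\FF(P)$. It is a normal subgroup with Sylow $p$-subgroup $\Aut_R(P)$. The Frattini argument gives
$$\Aut_\FF(P)=O^p(J)\cdot N_{\Aut_\FF(P)}(\Aut_R(P)).$$
The first factor is generated by basic automorphisms of the second kind. The elements of the second factor extend to $RP>P$, so they lie in $H_P$.

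The automorphisms of $S$ are basic of the first kind. So the last assertion follows from (F2), by downward induction on the order of the domain.
\end{proof}

The basic automorphisms of the first kind lie in $N_\FF(K(S))$. The next lemma supplies many normal subgroups of this subsystem.

\begin{lmm}\label{CS}
Every characteristic subgroup of $C(S)$ is normal in $N_\FF(K(S))$.
\end{lmm}

\begin{proof}
Set $K=K(S)$ and $\NN=N_\FF(K)$. It suffices to show that $C(S)$ is normal in $\NN$. Since $E_3(S)\le K$, Lemma \ref{classical}(i) shows that all elements of $C(S)$ of order dividing $p^2$ lie in $K$.

Let $P$ be essential in $\NN$, so that $K\le P$ is $\Aut_\NN(P)$-invariant. Let $\theta$ be a $p'$-automorphism of $P$ that centralizes $K$. Then $[P,\theta]\le C_P(K)$, and $\theta$ centralizes $C_P(K)$ by Lemma \ref{classical}(ii). Hence $\theta=1$. So the centralizer of $K$ in $\Aut_\NN(P)$ is a normal $p$-subgroup, and it is contained in $\Inn(P)$. As $P$ is centric, $N_{C(S)}(P)\le P$. Thus $C(S)\le P$, and $C(S)=C_P(K)$ is invariant under $\Aut_\NN(P)$. Now apply (F3).
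\end{proof}

\begin{lmm}\label{constrained}
Let $G$ be a group of characteristic $p$ with Sylow $p$-subgroup $S$. Let $M\unlhd S$ be a subgroup whose elements of order dividing $p^2$ are central in $M$. Then $\mho^1(M)\le O_p(G)$. In particular, if $\FF$ is a constrained system over $S$ and $A\unlhd S$ is abelian, then $\mho^1(A)\le O_p(\FF)$.
\end{lmm}

\begin{proof}
Let $R$ be the characteristic subgroup of $O_p(G)$ given by Lemma \ref{classical}(iii). A $p'$-element of $G$ that centralizes $R/\Phi(R)$ centralizes $R$, hence $O_p(G)$, and so is trivial. Therefore $C_G(R/\Phi(R))\le O_p(G)$. If $x\in M$, then $[R,x]\le R\cap M\le Z(M)$. So $x$ is quadratic on $R/\Phi(R)$, and $x^p$ centralizes this group. The last assertion follows from (F4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Set $M=D(C(S))$ and $X(S)=\mho^{11}(M)$. If $A\unlhd S$ is abelian, then $\mho^4(A)\le C(S)$ by Lemma \ref{KL}(i). So $\mho^{10}(A)\le M$ by Lemma \ref{powers}. This proves (i).

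Let $G$ be as in (ii), and set $\FF=\FF_S(G)$. The elements of $M$ of order dividing $p^6$ are central in $M$, so $\mho^1(M)\le O_p(G)$ by Lemma \ref{constrained}. Each essential subgroup $P$ contains $O_p(G)$, and hence $X(S)\le\mho^{10}(M\cap P)$. By Lemma \ref{coprime}, the basic automorphisms of the second kind centralize $X(S)$. Those of the first kind extend to morphisms that normalize $X(S)$, by Lemma \ref{CS}. So $X(S)$ is normal in $\FF$, by Proposition \ref{generation}. Since $X(S)\le O_p(G)$ and $\Aut_\FF(O_p(G))=\Aut_G(O_p(G))$, it is normal in $G$.
\end{proof}

\section{The proof of Theorem \ref{thmB}}\label{secB}

Fix $n\ge1$ and a saturated fusion system $\FF$ over $S$. The following notation is used for the rest of the paper:
$$\widehat T=I_{n+10}(C(S)),\qquad T=T_n(S)=\mho^{10}(\widehat T),\qquad W=\Aut_\FF(T).$$
Both $\widehat T$ and $T$ are abelian and characteristic in $S$, and $T$ has exponent at most $p^n$. By Lemma \ref{CS}, $\widehat T$ and $T$ are normal in $N_\FF(K(S))$. Hence so is every $W$-invariant subgroup of $T$.

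Suppose that $a$ has order $p^{2n+24}$ and lies in an abelian normal subgroup $A$ of $S$. Then $\mho^4(A)\le C(S)$, and Lemma \ref{powers} gives $a^{p^{n+14}}\in\widehat T$. So $T$ contains an element of order $p^n$. This proves Theorem \ref{thmB}(i).

\begin{lmm}\label{inherit}
Let $U\le T$ be fully centralized. Then $K(C_S(U))=K(S)$, so the basic automorphisms of the first kind of $C_\FF(U)$ lie in $N_\FF(K(S))$. Let $A$ be $\widehat T$ or $\mho^j(T)$ for some $j\ge0$, and let $\alpha$ be a basic automorphism of $C_\FF(U)$ whose domain contains $A$. Then $\alpha(\mho^{10}(A))=\mho^{10}(A)$.
\end{lmm}

\begin{proof}
Since $U\le\mho^4(\widehat T)$, Lemma \ref{KL} gives $L(S)\le C_S(U)$ and $K(C_S(U))=K(S)$. If $\alpha$ is of the first kind, it preserves $\mho^{10}(A)$ because this subgroup is normal in $N_\FF(K(S))$. If $\alpha$ is of the second kind, it centralizes $\mho^{10}(A)$ by Lemma \ref{coprime}.
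\end{proof}

The next result contains Theorem \ref{thmB}(ii).

\begin{prop}\label{control}
Let $X\le T$ and $\varphi\in\Hom_\FF(X,S)$.
\begin{enumerate}[(i)]
\item If $\varphi(X)$ is fully centralized, or is contained in $T$, then $\varphi$ is the restriction of an element of $W$.
\item If $\varphi(X)$ is fully centralized, then $\varphi$ extends to some $\chi\in\Hom_\FF(C_S(X),S)$ with $\chi(T)=T$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $\varphi(X)$ is fully centralized. To prove (i) we may replace $X$ by a $W$-conjugate. So assume that $|C_S(X)|$ is maximal among the $W$-conjugates of $X$. Extend $\varphi$ to $C_S(X)$, and write the extension as a composite of restrictions of basic automorphisms $\alpha_1,\dots,\alpha_m$. Let $\varphi_i$ be the composite of the first $i$ of them, with $\varphi_0$ the inclusion.

Assume that $\varphi_{i-1}|_X$ is the restriction of an element of $W$. By maximality,
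$$\varphi_{i-1}(C_S(X))=C_S(\varphi_{i-1}(X))\ge\widehat T.$$
So the domain of $\alpha_i$ contains $\widehat T$, and $\alpha_i(T)=T$ by Lemma \ref{inherit} with $U=1$. Thus $\varphi_i|_X$ is also the restriction of an element of $W$. By induction, so is $\varphi$.

If instead $\varphi(X)\le T$, choose $\psi\in\Hom_\FF(\varphi(X),S)$ with fully centralized image, and apply the first case to $\psi$ and to $\psi\varphi$. This proves (i).

For (ii), set $X'=\varphi(X)$ and let $w\in W$ extend $\varphi$. The Sylow axiom in $C_\FF(X')$ shows that $\Aut_{C_S(X')}(T)$ is a Sylow $p$-subgroup of $C_W(X')$. After multiplying $w$ by an element of $C_W(X')$, we may therefore assume that $w\Aut_{C_S(X)}(T)w^{-1}\le\Aut_S(T)$. As $T$ is normal in $S$, the extension axiom extends $w$ to $C_S(X)$.
\end{proof}

We now construct roots. Their kernels will be the maximal subgroups of $T$ in whose centralizers some element still leaves $T$.

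\begin{defi}
Let $O\le\mho^{10}(T)$ be $W$-invariant. We denote by $\UU(O)$ the set of subgroups $U\le T$ for which there exist $x\in O$ and $\varphi\in\Hom_\FF(\gen{U,x},S)$ with $\varphi(U)\le T$ and $\varphi(x)\notin T$.
\end{defi}

The set $\UU(O)$ is $W$-invariant and grows with $O$. By Proposition \ref{control}, each of its maximal members has a fully centralized $W$-conjugate, which is again a maximal member.

\begin{prop}\label{roots}
Let $O\le\mho^{10}(T)$ be $W$-invariant, and let $U$ be a fully centralized maximal member of $\UU(O)$. Then $O\not\le U$, and $U$ is the kernel of a root $(U,Q)$.

More precisely, there are an essential subgroup $P$ of $C_\FF(U)$, an automorphism $g\in\Aut_{C_\FF(U)}(P)$, and an element $t\in N_T(P)$, with the following properties. Set $B=T\cap P$, $B'=g(B)$ and $t'=gc_tg^{-1}$. Then
$$Q=BB',\qquad B\cap B'=U,\qquad |B/U|=p,\qquad t^p\in B,$$
and $c_t$ and $t'$ act nontrivially on $Q/U$.
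\end{prop}

\begin{proof}
Set $\EE=C_\FF(U)$, and use bars for images modulo $U$. Let $x$ and $\varphi$ be as in the definition of $\UU(O)$. By Proposition \ref{control}(ii), $\varphi^{-1}\colon\varphi(U)\to U$ extends to a morphism $\chi$ on $C_S(\varphi(U))$ with $\chi(T)=T$. Then $\chi\varphi$ lies in $\EE$ and sends $x$ outside $T$. So $O$ is not strongly closed in $\EE$, and in particular $O\not\le U$.

By Lemma \ref{inherit}, the $\EE$-automorphisms of $C_S(U)$ preserve $O$. By (F2), there is therefore an essential subgroup $P$ of $\EE$ such that $O\cap P$ is not invariant under $\Gamma=\Aut_\EE(P)$. Choose such a $P$ of maximal order. Let $\Gamma_0<\Gamma$ be the stabilizer of $O\cap P$. By (F2) and the choice of $P$, we have $H_P\le\Gamma_0$. Set $B=T\cap P$, and note that $U\le B$ and $O\cap P\not\le U$.

\step{1}{$T$ is not contained in $P$.}

Suppose that $T\le P$. Basic automorphisms of $P$ of the first kind preserve $O$, and those of the second kind centralize $\mho^{10}(T)\ge O$. Since $H_P\le\Gamma_0$, Proposition \ref{generation} applied to $\EE$ gives $\Gamma=\Gamma_0$, a contradiction.

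We may thus fix $t\in N_T(P)\setminus P$ with $t^p\in B$.

\step{2}{If $\psi\in\Hom_\EE(B,P)$ and $\psi(B)\cap B>U$, then $\psi(O\cap P)=O\cap P$.}

The subgroup $U'=\psi^{-1}(\psi(B)\cap B)$ properly contains $U$, so $U'\notin\UU(O)$. As $\psi(U')\le T$, it follows that $\psi(O\cap P)\le T$. By Proposition \ref{control}(i), the restriction of $\psi$ to $O\cap P$ comes from $W$. Hence $\psi(O\cap P)\le O\cap P$, and equality holds.

\medskip
Fix $g\in\Gamma\setminus\Gamma_0$, and set
$$B'=g(B),\qquad O'=g(O\cap P),\qquad Q=BB'.$$
By Step 2, $B\cap B'=U$. Since $B$ and $B'$ are abelian and normal in $P$, the group $\ov Q=\ov B\times\ov{B'}$ is abelian. Also $Q\cap T=B$, $B'\cap T=U$ and $\ov{O'}\ne1$.

\step{3}{$C_{\ov T}(y)=\ov B$ for every nontrivial $y\in\ov{B'}$.}

We first prove the following claim.
\begin{itemize}
\item[($*$)] If $s\in T$, $[s,Q]\le B$, and $s$ centralizes a nontrivial element of $\ov{B'}$, then $s$ normalizes $O'$ and $[s,O']\le U$.
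\end{itemize}
Indeed, $s$ normalizes $Q$, so $\psi=g^{-1}c_sg$ defines an $\EE$-morphism $B\to P$, and $\psi(B)\cap B>U$. By Step 2, $s$ normalizes $O'$. Hence $[s,O']\le B'\cap T=U$.

Next consider $T_1=\{s\in T\mid[s,O']\le U\}$. This subgroup contains $B$ and is normalized by $P$. If $T_1>B$, then there is $s\in T_1\setminus B$ with $[s,P]\le B$. Such an $s$ normalizes $P$ and is not in $P$, so $c_s\in\Gamma_0$ is a $p$-element which is not inner. By ($*$), $c_s$ also lies in $g\Gamma_0g^{-1}$, the stabilizer of $O'$. This contradicts (F2). So $T_1=B$.

Finally let $1\ne y\in\ov{B'}$. The group $C_{\ov T}(y)$ contains $\ov B$ and is normalized by $Q$. If it is larger than $\ov B$, then some $s\in T\setminus B$ centralizes $y$ and satisfies $[s,Q]\le B$. By ($*$), $s\in T_1=B$, a contradiction.

\step{4}{$(U,Q)$ is a root.}

The element $t$ is quadratic on $\ov Q$, and $t^p$ centralizes $\ov Q$. So $t$ centralizes $\mho^1(\ov{B'})$. By Step 3, $t$ centralizes no nontrivial element of $\ov{B'}$. Hence $\ov{B'}$ and $\ov B$ are elementary abelian.

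If $|\ov{B'}|\ge p^2$, then Step 3 and Lemma \ref{linear}(iv) give $\mho^1(\ov T)\le\ov B$, and so $\mho^2(\ov T)=1$. This is impossible, since $1\ne\ov O\le\mho^{10}(\ov T)$. Thus $|\ov B|=|\ov{B'}|=p$, and $t$ induces a nontrivial transvection of $\ov Q$ fixing $\ov B$.

The automorphism $t'=gc_tg^{-1}$ centralizes $B'$ and $P/B'$, so it preserves $Q$. It is a non-inner $p$-element of $g\Gamma_0g^{-1}$, so $t'\notin\Gamma_0$ by (F2). By Step 2, $t'$ does not preserve $\ov B$. Hence $t'$ induces a nontrivial transvection of $\ov Q$ fixing $\ov{B'}$. The two transvections generate $SL_2(p)$, which is condition (a) in the definition of a root. Condition (b) follows from Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(iii)]
Let $O\le\mho^{10}(T)$ be $W$-invariant. If $O$ is not normal in $\FF$, then by (F3) some morphism sends an element $x\in O$ outside $O$. By Proposition \ref{control}(i), it sends $x$ outside $T$. So $1\in\UU(O)$, and Proposition \ref{roots} gives a root whose kernel does not contain $O$.

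Conversely, let $(U,Q)$ be a root with $O\not\le U$. Then $OU/U$ is a nontrivial $Q$-invariant subgroup of $T/U$, so it contains $C_{T/U}(Q)$. Hence $(O\cap Q)U/U$ has order $p$. It is not invariant under $SL_2(p)$, so $O$ is not normal in $\FF$.
\end{proof}

\section{The proof of Theorem \ref{thmC}}

We begin with two lemmas about a fixed root $(U,Q)$. Bars denote images modulo $U$, and we set
$$R=C_S(U),\qquad \ov\EE=C_\FF(U)/U,\qquad B=Q\cap T.$$

\begin{lmm}\label{notconstrained}
Suppose that $\ov T$ has exponent at least $p^3$. If $X\le U$ is fully centralized, then $C_\FF(X)$ is not constrained.
\end{lmm}

\begin{proof}
Since $\mho^1(\ov T)\not\le\ov B$, there is $s\in\mho^1(T)\setminus B$ with $[s,Q]\le B$. Then $s$ normalizes $Q$, centralizes $U$, and acts nontrivially on $\ov Q$. If $C_\FF(X)$ is constrained, then $s\in O_p(C_\FF(X))$ by Lemma \ref{constrained}. By (F3), $c_s$ then lies in a normal $p$-subgroup of $\Aut_{C_\FF(U)}(Q)$. But a subgroup of $GL_2(p)$ that contains $SL_2(p)$ has no nontrivial normal $p$-subgroup.
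\end{proof}

\begin{lmm}\label{path}
Suppose that $\ov T$ has exponent at least $p^{14}$, and set $V=\mho^{11}(\ov T)$.
\begin{enumerate}[(i)]
\item The $Q$-invariant subgroups of $\ov T$ are totally ordered by inclusion, and $\Omega_2(\ov T)\le V$.
\item Let $u\in\ov R$ have order $p$ and centralize $\Omega_2(\ov T)$. Then $V\le C_{\ov R}(u)$, and there is $\psi\in\Hom_{\ov\EE}(C_{\ov R}(u),\ov R)$ such that $\psi(V)=V$ and $\gen{\psi(u)}$ is fully $\ov\EE$-centralized.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $y\in\ov Q\setminus\ov B$. The nilpotent endomorphism $y-1$ of $\ov T$ has kernel of order $p$. So the kernel of $(y-1)^i$ has order at most $p^i$, and it contains every invariant subgroup of order $p^i$. This gives the total order. Since $V$ has exponent at least $p^3$, it must contain $\Omega_2(\ov T)$.

By Lemma \ref{linear}(iii), $u$ centralizes $\mho^1(\ov T)\ge V$. Among all $\psi\in\Hom_{\ov\EE}(C_{\ov R}(u),\ov R)$ with $\psi(V)=V$, choose one with $|C_{\ov R}(\psi(u))|$ maximal, and set $v=\psi(u)$. Take $\varphi\in\Hom_{\ov\EE}(C_{\ov R}(v),\ov R)$ with $\gen{\varphi(v)}$ fully centralized. Write $\varphi$ as a composite of restrictions of maps induced by basic automorphisms $\alpha_1,\dots,\alpha_m$ of $C_\FF(U)$. Let $\varphi_i$ be the composite of the first $i$ of them.

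Assume that $\varphi_{i-1}(V)=V$, and set $v'=\varphi_{i-1}(v)$. By the choice of $\psi$, we have $\varphi_{i-1}(C_{\ov R}(v))=C_{\ov R}(v')$. The element $v'$ has order $p$ and centralizes $V\ge\Omega_2(\ov T)$, so it centralizes $\mho^1(\ov T)$. Therefore the domain of $\alpha_i$ contains $\mho^1(T)$, and $\varphi_i(V)=V$ by Lemma \ref{inherit}. By induction $\varphi(V)=V$. The choice of $\psi$ now shows that $\gen v$ is fully centralized.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We start with (ii). Suppose that $z\in Z(S)$ has order $p^{21}$, and take $n=11$. Then $z\in\widehat T$, so $z_1=z^{p^{10}}$ is an element of $T$ of order $p^{11}$. The nontrivial subgroup $\mho^{10}(T)$ is not normal in $\FF$. By Theorem \ref{thmB}(iii), there is a root $(U,Q)$ such that $T/U$ has exponent $p^{11}$. As $z_1$ centralizes $Q$, it lies in $Q\cap T$, and so $z_1^p\in U$. By Lemma \ref{notconstrained}, $C_\FF(\gen{z_1^p})$ is not constrained. Since $\gen{z_1^p}$ is a nontrivial normal subgroup of $S$, this contradicts the hypothesis, by (F5).

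For (i), suppose that $S$ has an abelian normal subgroup of exponent at least $p^{52}$, and take $n=14$. Then $O=\mho^{13}(T)$ is nontrivial, so it is not normal in $\FF$ and $1\in\UU(O)$. Let $U$, $Q$, $P$, $B$, $B'$, $t$ and $t'$ be given by Proposition \ref{roots}. The group $T/U$ has exponent $p^{14}$, so $U=1$ by Lemma \ref{notconstrained} and (F5). Thus $P$ is essential in $\FF$. By Lemma \ref{classical}(iv), it suffices to show that $P=Q$.

\step{1}{$P=Q\times P_0$, where $P_0=C_P(t)\cap C_P(t')$.}

The subgroups $B$ and $B'$ are normal of order $p$ in $P$, hence central. Since $[P,t]\le B$ and $[P,t']\le B'$, each of $C_P(t)$ and $C_P(t')$ has index $p$ in $P$. These two subgroups meet $Q$ in $B$ and $B'$ respectively. So $P_0\cap Q=1$ and $|P:P_0|\le p^2$, as required.

\medskip
Assume from now on that $P_0\ne1$. Fix $u\in P_0$ of order $p$, and let $y$ generate $B'$.

\step{2}{$u$ centralizes $\Omega_2(T)$.}

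The subgroup $B\gen t$ is $Q$-invariant of order $p^2$. For each $k$, the subgroup $C_T(yu^k)$ is $Q$-invariant and does not contain $t$. By Lemma \ref{path}(i),
$$C_T(yu^k)\le B\le C_T(u).$$
Applying Lemma \ref{linear}(iv) to $\gen{y,u}$, we get $\mho^1(T)\le C_T(u)$. Finally $\Omega_2(T)\le\mho^1(T)$, again by Lemma \ref{path}(i).

\step{3}{The contradiction.}

Let $V=\mho^{11}(T)$, and let $\psi$ be given by Lemma \ref{path}(ii). The system $\EE=C_\FF(\gen{\psi(u)})$ is constrained, and $V$ is an abelian normal subgroup of its Sylow group. So $\mho^1(V)\le O_p(\EE)$ by Lemma \ref{constrained}. Since $|\mho^1(V)|\ge p^2$, Lemma \ref{path}(i) gives $t\in\mho^1(V)$. Hence $\psi(t)\in O_p(\EE)$.

By (F3), the nontrivial automorphism of $\psi(Q)$ induced by $\psi(t)$ lies in a normal $p$-subgroup of $\Aut_\EE(\psi(Q))$. However, $c_t$ and $t'$ both fix $u$, so $\Aut_\EE(\psi(Q))$ contains $SL_2(p)$. This is a contradiction.
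\end{proof}

\section{The proof of Theorem \ref{thmD}}

In this section $p=2$, $O_2(\FF)=1$, and $T$ has exponent $2^n$ with $n\ge15$. We first choose a suitable root.

Proposition \ref{roots}, applied to $\mho^{n-1}(T)$, gives a root $(U_0,Q_0)$ such that $U_0\in\UU(\mho^{n-1}(T))$ and $T/U_0$ has exponent $2^n$. The group $T/U_0$ is abelian of index $2$ in the $2$-group of maximal class $TQ_0/U_0$, so it is cyclic.

Let $U\ge U_0$ be a maximal member of $\UU(\mho^{10}(T))$. After conjugating both $U_0$ and $U$ by an element of $W$, we may assume that $U$ is fully centralized. Then $U$ is the kernel of a root $(U,Q)$, and $|T/U|\ge2^{11}$. The group $Q$ acts on the cyclic group $T/U_0$ and centralizes $U/U_0$. If $|U/U_0|\ge4$, then $Q$ acts by powers congruent to $1$ modulo $4$, and so it centralizes $\Omega_2(T/U)$. This is not the case. Hence $T/U$ is cyclic of order at least $2^{n-1}\ge2^{14}$.

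We keep the notation $R$, $\ov\EE$ and $B$ of the previous section. Let $a\in\ov T$ have order $4$, and set $z=a^2\in Z(\ov R)$. Let $\ZZ$ be the set of $\ov\EE$-conjugates of $z$ in $\ov R$. It contains all the involutions of $\ov Q$.

\begin{proof}[Proof of Theorem \ref{thmD}]
We show that $\ZZ$ generates a dihedral group that supports the required subsystem.

\step{1}{Every $y\in\ZZ\setminus\{z\}$ inverts $a$.}

Suppose that $u\in\ZZ$ centralizes $a$, and let $\psi$ be given by Lemma \ref{path}(ii). Then $\psi(z)=z$. The element $\psi(u)$ is a fully centralized conjugate of the central element $z$, so it is central in $\ov R$. By the extension axiom, some $\ov\EE$-automorphism of $\ov R$ sends $\psi(u)$ to $z$. By Lemma \ref{inherit}, all such automorphisms preserve $\ov T$, so they fix $z$. Hence $\psi(u)=z$, and $u=z$.

\step{2}{If $y,y_1\in\ZZ\setminus\{z\}$ commute, then $y_1\in\{y,yz\}$.}

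Suppose otherwise. We have $y_1z=ay_1a^{-1}\in\ZZ$. Choose $\varphi\in\Hom_{\ov\EE}(C_{\ov R}(y),\ov R)$ with $\varphi(y)=z$. Then $\varphi(z)$, $\varphi(y_1)$ and $\varphi(y_1z)$ all lie in $\ZZ\setminus\{z\}$. So each of them inverts $a$, although their product is $1$.

\step{3}{$\ZZ$ is the set of involutions of a dihedral group $\Delta$ with $|\Delta|\ge|\ov T|$.}

Let $y\in\ov Q\setminus\ov B$. The $\ov T$-conjugates of $y$ form the coset $y\mho^1(\ov T)$. They generate a dihedral group of order $|\ov T|$, all of whose involutions lie in $\ZZ$. Let $\Delta$ be maximal among the dihedral subgroups of $\ov R$ that contain this group and have all their involutions in $\ZZ$. Let $\Delta_0$ be its cyclic subgroup of index $2$, so that $a\in\Delta_0$.

Suppose that $\ZZ\not\subseteq\Delta$. Let $H$ be maximal among the subgroups of $\ov R$ with $H\cap\ZZ=\Delta\cap\ZZ$. Then $N_{\ov R}(H)$ is larger than $H$ and normalizes $\Delta$. So some $y'\in\ZZ\setminus\Delta$ normalizes $\Delta$. By Step 2, $y'$ commutes with no noncentral involution of $\Delta$. By Step 1, $y'$ conjugates each $d\in\Delta_0$ to $d^{-1}$ or $d^{-1}z$.

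Write $y'yy'=yb$ with $b\in\Delta_0$. If $b=d^2$ for some $d\in\Delta_0$, then $y'$ conjugates $yd$ to $yd$ or $ydz$. In the second case it centralizes $yda$. Both cases are impossible, so $b$ generates $\Delta_0$. But then $\gen{y,y'}$ is a dihedral group which properly contains $\Delta$ and has all its involutions in $\ZZ$. This contradicts the choice of $\Delta$.

\step{4}{$\Delta$ is strongly closed in $\ov\EE$.}

Let $\ov P$ be $\ov R$ or an essential subgroup of $\ov\EE$, and set $C=\Delta\cap\ov P$. If $C$ is generated by involutions, then it is generated by $\ZZ\cap\ov P$, and it is invariant under $\Aut_{\ov\EE}(\ov P)$. By (F2), it suffices to rule out the remaining case, in which $\ov P$ is essential and $C$ is cyclic of order at least $4$.

In that case $\ZZ\cap\ov P=\{z\}$, so every $\alpha\in\Aut_{\ov\EE}(\ov P)$ fixes $z$. Thus $\alpha$ is induced by an $\FF$-morphism that preserves $B$. By the maximality of $U$, we have $B\notin\UU(\mho^{10}(T))$. Since $a\in\mho^{10}(\ov T)$, it follows that $\alpha(a)\in\ov T$. Hence $\alpha(\gen a)=\gen a$.

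As $\Delta$ is normal in $\ov R$ and is not contained in $\ov P$, there is $x\in N_\Delta(\ov P)\setminus\ov P$, and $[\ov P,x]\le C$. We claim that
$$[C',x]\le\Phi(C)\qquad\text{for every }C'=\alpha(C),\ \alpha\in\Aut_{\ov\EE}(\ov P).$$
This is clear if $C'=C$. Otherwise $Z=C\cap C'$ has the same index $k\ge2$ in $C$ and in $C'$. It contains $a$, it is central in $CC'$, and it contains $[C,C']$. Let $c'$ generate $C'$, and suppose that $xc'x^{-1}=cc'$ with $c$ a generator of $C$. Then
$$xc'^kx^{-1}=c^kc'^k[c',c]^{\pm k(k-1)/2}.$$
Both $c^k$ and $c'^k$ generate $Z$, so their product lies in $\Phi(Z)$. Since $[c',c]^k=1$, the last factor has order at most $2$, and it also lies in $\Phi(Z)$. But $x$ normalizes $Z$, so the left side generates $Z$. This contradiction proves the claim.

Let $M$ be the product of all the groups $\alpha(C)$. By the claim, $c_x$ acts trivially on $M/\Phi(M)$, and it also acts trivially on $\ov P/M$. The elements of $\Aut_{\ov\EE}(\ov P)$ with these two properties form a normal $2$-subgroup. So $c_x$ is inner, and $x\in\ov P$, a contradiction.

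\step{5}{The normal subsystem.}

Let $\DD$ be the fusion system over $\Delta$ generated by $\Inn(\Delta)$ and the groups $\Aut(Y)$, for all four-subgroups $Y\le\Delta$. This is the $2$-fusion system of $PSL_2(q)$ for a suitable odd $q$ \cite[\S4.1]{AOV}. It is invariant under $\Aut(\Delta)$, and $\Aut_\DD(\Delta)=\Inn(\Delta)$.

Let $Y=\gen{z,y}$ be a four-subgroup of $\Delta$, and let $\varphi$ be as in Step 2. Then $c_a$ acts nontrivially on $Y$ and on $\varphi(Y)$, and fixes $z$. So $\Aut_{\ov\EE}(Y)$ contains an involution that fixes $z$ and an involution that fixes $\varphi^{-1}(z)=y$. Hence $\DD\subseteq\ov\EE$.

Finally let $X\le Y\le\Delta$ be arbitrary, and let $\gamma\in\Hom_{\ov\EE}(Y,\ov R)$. By Step 4, $\gamma(Y)\le\Delta$. If $Y$ is elementary abelian, then $\Hom_\DD(X,Y)$ and $\Hom_\DD(\gamma(X),\gamma(Y))$ both consist of all monomorphisms. Otherwise $Y$ is cyclic of order at least $4$ or dihedral of order at least $8$, and $\gamma$ extends to an automorphism of $\Delta$. In both cases conjugation by $\gamma$ carries the first set of morphisms onto the second. So $\DD$ is normal in $\ov\EE$.
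\end{proof}

\section{Examples and the problem of classification}

One of the conjectures in \cite{Gon1} asserts that there are finitely many irreducible $p$-local compact groups of each rank. Theorem \ref{thmC} gives an effective statement of the same kind for finite systems of characteristic $p$-type.

\begin{cor}
Let $\FF$ be a saturated fusion system of characteristic $p$-type over $S$, with $O_p(\FF)=1$. Let $r$ be the largest rank of an abelian normal subgroup of $S$. Then either $S$ has maximal class, or $|S|\le p^{51r(r+1)}$.
\end{cor}

\begin{proof}
Suppose that $S$ does not have maximal class, and let $A$ be a maximal abelian normal subgroup. Then $|A|\le p^{51r}$ by Theorem \ref{thmC}. Since $A=C_S(A)$, we have $|S/A|\le|\Aut(A)|\le|A|^r$.
\end{proof}

\begin{expl}
The word ``normal'' cannot be removed from the hypotheses on abelian subgroups. For $m\ge3$, the minimal parabolic subgroups of $PSL_m(p)$ that contain a given Borel subgroup have characteristic $p$, share a Sylow $p$-subgroup $S$, and generate a simple group. Thus $X(S)=1$, while $S$ has elements of order at least $m$. The case of $PSL_3(2)$, where $S$ has a cyclic normal subgroup of order $4$, also shows that the number $21$ in Theorem \ref{thmA} cannot be lowered below $2$. We do not expect any of our constants to be optimal.
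\end{expl}

\begin{expl}
The second case of Theorem \ref{thmC}(i) occurs with arbitrarily large exponent. For $p=2$, take the fusion system of $PSL_2(q)$ with $q\equiv1\pmod{2^m}$. For odd $p$, take that of $PSL_p(q)$ with $q\equiv1\pmod{p^m}$. Many other systems over groups of maximal class, most of them exotic, are described in \cite{GP,OR}, and compact analogues appear in \cite{GLR,OR}.
\end{expl}

\begin{rmk}
Let $(U,Q)$ be a root such that $T/U$ has exponent at least $p^3$. Then $[T/U,Q]$ has index $p$ in $T/U$, and it is a module over $\Z[\zeta_p]$ of exponent at least $p^2$. So it has rank at least $p-1$. By Theorem \ref{thmB}(iii), $\mho^{10}(T)$ is therefore normal in $\FF$ whenever $T$ has rank less than $p-1$. For cyclic $T$, this is the finite form of the fact, proved in \cite{Gon1}, that at odd primes the torus of a $p$-local compact group of rank $1$ is normal.
\end{rmk}

Outside characteristic $p$-type, our results produce the torus, the Weyl group and the roots, but they do not identify the fusion system. To do so one would have to show how the rank one subsystems fit together. At the prime $2$, Theorem \ref{thmD} suggests the following special case of Solomon's conjecture on exotic $2$-fusion systems (see \cite{HS}), which we have not proved.

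\begin{conjec}
There is a constant $c$ such that every simple fusion system over a finite $2$-group with an abelian normal subgroup of exponent at least $2^c$ is the fusion system of a group of Lie type in odd characteristic, or a Benson--Solomon system.
\end{conjec}

\end{document}
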